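\documentclass{amsart}
\usepackage{amssymb}

\def\L{\mathcal{L}}
\def\B{\mathcal{B}}
\def\V{\mathcal{V}}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\one{\mathbf 1}
\def\htau{{\widehat\tau}}
\def\tor{{\rm tor}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\title[Classification and range of dimension triples]{Dimension groups for interval maps:\\ Classification and range}
\author{Claude}
\date{Autonomous unpublished manuscript}

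\begin{abstract}
Shultz's classification of continuous transitive interval maps by their dimension modules with generators is extended to all piecewise monotonic maps. We also prove a converse to his structure theorem, determining which dimension triples come from transitive maps that are not essentially injective. The answer is complete apart from a countable family of triples of infinite rank whose scaling factor is a Salem number. The case of finite rank proves the Generalized Spectral Conjecture of Boyle and Handelman over the integers.
\end{abstract}

\maketitle

\section{Introduction}

Krieger \cite{Kri} attached to a shift of finite type a dimension group with an automorphism, and showed that this triple classifies mixing shifts up to shift equivalence. Shultz \cite{Shu1} defined a dimension triple $(DG(\tau),DG(\tau)^+,\L_*)$ for every piecewise monotonic map $\tau$ of the interval. In \cite{Shu2} he proved two theorems about transitive maps. The first says that a continuous transitive map is determined by its triple, a canonical list of generators, and one sign. The second says that if $\tau$ is transitive and not essentially injective, then $DG(\tau)$ is a finite direct sum of simple dimension groups with unique states, which $\L_*$ permutes cyclically. In this paper we remove the hypotheses from the first theorem, and turn the second into a characterization.

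Neither continuity nor transitivity is needed for the classification. The triple, with generators and the signs of the branches, determines the combinatorics of any piecewise monotonic map (Theorem \ref{class}). It determines the map up to conjugacy whenever the generalized orbit of the partition points is dense. Shultz's proof goes through a model of constant slope. Ours uses only the order on $DG(\tau)$, in the spirit of kneading theory \cite{MT}, and is short.

Most of the paper concerns the range of the invariant (Theorem \ref{main}). Each simple summand of $DG(\tau)$ is a finitely generated $\Z[t,t^{-1}]$ module, ordered by a state that $t$ scales by a factor $s>1$. We show that the eigenvalues of $t$ on its torsion submodule are algebraic integers dominated by $s$. In finite rank they also satisfy trace inequalities, and in infinite rank there is an obstruction when $s$ is a Pisot number. Conversely, with one exception described below, every ordered module that meets these conditions comes from a topologically exact map of constant slope $s$. The earlier results that we know are computations for particular families, such as Markov, unimodal and multimodal maps and $\beta$-transformations \cite{Shu1,Shu2}.

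In finite rank the question is which modules come from primitive integer matrices. Boyle and Handelman \cite{BH91,BH93} conjectured that the only constraints are those on the nonzero spectrum. This is their Generalized Spectral Conjecture, which they proved over $\Z$ when all eigenvalues are rational. Kim, Ormes and Roush \cite{KOR} showed that every admissible spectrum occurs, but their theorem does not prescribe the module; see the discussion in \cite[\S4]{BS}. Using their theorem, we prove the conjecture over $\Z$ (Corollary \ref{gsc}).

The case that we leave undecided is that of modules of infinite rank for which $s$ is a Salem number and the state takes its values in $\Q(s)$. It is tied to Schmidt's conjecture on $\beta$-expansions \cite{Sch}, as we explain at the end of \S8.

The method is to work over Harbater's ring of integer Laurent series converging on a punctured disc \cite{Har}. Over this ring a presentation of the given module can be changed by elementary operations into a nonnegative model. Truncating the operations gives a presentation of the original module which is very close to the model, and the small negative terms can then be absorbed. The use of polynomial matrices and of path expansions comes from \cite{KOR,BW}. Approximation of elementary matrices over a dense subring is used for real matrices in \cite{BS}. To show that certain orbits are infinite we let a conjugate of the orbit escape to infinity, as Akiyama \cite{Aki} does for $\beta$-expansions.

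After reviewing background in \S2, we prove the classification theorem in \S3. In \S4 we state the range theorem and prove that its conditions are necessary. Sections 5 and 6 produce nonnegative presentations and turn them into interval maps. These are applied to modules of finite rank in \S7 and of infinite rank in \S8. The algebra of Harbater's ring is in an appendix.

\section{Background}

We follow the conventions of \cite[\S2]{Shu2}. Let $\tau$ be a piecewise monotonic map of $I=[0,1]$, with maximal partition $C=\{a_0<\dots<a_n\}$ and branches $\tau_i:[a_{i-1},a_i]\to I$. We write $\htau(x)$ for the set of one-sided limits of $\tau$ at $x$. The \emph{generalized orbit} $I_1$ is the least set that contains $C$ and is closed under all $\tau_i$ and $\tau_i^{-1}$. Splitting each $b\in I_1\setminus\{0,1\}$ into two points $b^-<b^+$ gives an ordered compact space $X$, on which $\tau$ lifts to a local homeomorphism $\sigma$.

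We identify $C(X,\Z)$ with the integer valued step functions on $I$ whose jumps lie in $I_1$. For $b,c\in I_1$, $I(b,c)$ is the characteristic function of the interval between $b$ and $c$. The transfer operator is $\L f(x)=\sum_{\sigma y=x}f(y)$. The group $DG(\tau)$ is $C(X,\Z)$ modulo the functions killed by a power of $\L$, with $[f]\ge0$ iff $\L^kf\ge0$ for some $k$. The induced map $\L_*$ is injective, and is an automorphism if $\tau$ is surjective. An isomorphism of triples is an order isomorphism commuting with $\L_*$.

A map is \emph{essentially injective} if no two disjoint intervals have the same image. It is \emph{topologically exact} if each nonempty open set is carried onto $I$ by a power of $\htau$. The \emph{strict order} given by a homomorphism $\omega$ into $\R$ has positive cone $\{0\}\cup\{\omega>0\}$.

\begin{theorem}[Shultz {\cite[2.12, 4.3, 4.5, 5.3, 5.5]{Shu2}}]\label{shultz}
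Let $\tau$ be piecewise monotonic.
\begin{enumerate}
\item If $\tau$ is surjective, the functions $I(a_{i-1},a_i)$ and $I(\tau_ia_i,\tau_{i+1}a_i)$ generate $DG(\tau)$ as a $\Z[\L_*,\L_*^{-1}]$ module.
\item Let $\tau$ be transitive and not essentially injective, with entropy $h$. Then $h>0$, and there is a non-atomic probability measure $\mu$ on $X$, of full support, with $\mu\circ\L=e^h\mu$. There is a clopen partition $X^1,\dots,X^N$ of $X$, cyclically permuted by $\sigma$, such that $DG(\tau)=\bigoplus G_i$ as an ordered group. Here $G_i$ consists of the classes supported in $X^i$, and has the strict order given by $\mu$. If $f\in C(X,\Z)$ is supported in $X^1$, then $(e^{-h}\L)^{Nk}f\to\mu(f)\phi$ uniformly, for a fixed continuous function $\phi$.
\item If $\tau$ is topologically exact, there is just one probability measure that $\L$ scales by a constant, and it gives $DG(\tau)$ the strict order.
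\end{enumerate}
\end{theorem}

Write $\partial f(x)$ for the jump of a step function at $x\in(0,1)$. If $y\notin\htau(C)$, then
\begin{equation}\label{jump}
\partial(\L f)(y)=\sum_{\tau x=y}\pm\,\partial f(x).
\end{equation}
Let $Y=\bigcup_{k\ge0}\htau^k(C)$. The points whose forward orbit meets $Y$ form a set closed under all $\tau_i^{\pm1}$, so every point of $I_1$ eventually lands in $Y$.

\begin{lemma}\label{torsion}
Let $\tau$ be surjective. Then $DG(\tau)$ is a torsion $\Z[\L_*,\L_*^{-1}]$ module iff $Y$ is finite.
\end{lemma}

\begin{proof}
If $Y$ is finite, the step functions with jumps in $Y$ form an $\L$-invariant group of finite rank, which contains the generators in Theorem \ref{shultz}(i).

Suppose $Y$ is infinite. Put $Y_k=\bigcup_{j\le k}\htau^j(C)$ and $U_k=Y_k\setminus Y_{k-1}$ for $k\ge1$. Each $U_k$ is nonempty and misses $C$, and $U_{k+1}\subset\tau(U_k)$. So from some $k_0$ on, $\tau$ is a bijection from $U_k$ to $U_{k+1}$. Take $b\in U_{k_0}$. By \eqref{jump} and induction, $\L^kI(0,b)$ has all its jumps in $Y_{k_0+k}$, and has a jump at $\tau^kb\in U_{k_0+k}$. These functions are therefore independent, and $[I(0,b)]$ is not a torsion element.
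\end{proof}

The \emph{net traces} of a matrix or linear map $A$ are the numbers $\sum_{k\mid n}\mu_0(n/k)\tr A^k$ for $n\ge1$, where $\mu_0$ is the M\"obius function. They depend only on the nonzero spectrum. For a nonnegative integer matrix they count the points of least period $n$ in the edge shift.

\begin{theorem}[Kim, Ormes, Roush \cite{KOR}]\label{kor}
A list $\lambda_1,\dots,\lambda_d$ of nonzero complex numbers is the nonzero spectrum of a primitive integer matrix iff $\prod(t-\lambda_i)\in\Z[t]$, one entry is positive and exceeds the moduli of all the others, and all net traces are nonnegative.
\end{theorem}

\section{Dimension triples as complete invariants}

For $b\in I_1$ put $\langle b\rangle=[I(0,b)]$. Let $\epsilon_i=\pm1$ according as $\tau_i$ increases or decreases. The \emph{marking} of $DG(\tau)$ consists of the elements
\[
E_i=\langle a_i\rangle-\langle a_{i-1}\rangle\ \ (1\le i\le n),\qquad
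D_i=\langle\tau_{i+1}a_i\rangle-\langle\tau_ia_i\rangle\ \ (1\le i<n),
\]
and $D_0=\langle\tau_10\rangle$. Apart from $D_0$, these are the generators of Theorem \ref{shultz}(i), up to sign.

\begin{definition}
Two maps $\tau,\tau'$ with $n$ branches are \emph{combinatorially equivalent} if there is an increasing bijection $h:I_1\to I_1'$ with $h(a_i)=a_i'$ and $h\tau_i=\tau_i'h$ on $I_1\cap[a_{i-1},a_i]$ for all $i$.
\end{definition}

\begin{theorem}\label{class}
Two piecewise monotonic maps are combinatorially equivalent iff they have the same signs $\epsilon_1,\dots,\epsilon_n$ and there is an isomorphism $\Phi$ of their dimension triples that preserves the markings. For surjective maps, $D_0$ may be left out of the marking. If $I_1$ and $I_1'$ are dense, a combinatorial equivalence extends to an increasing conjugacy (values at partition points being ignored).
\end{theorem}

\begin{proof}
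A combinatorial equivalence preserves the signs, and $I(b,c)\mapsto I(hb,hc)$ induces the required $\Phi$.

Conversely, let $\Phi$ be given. No power of $\L$ kills a nonzero nonnegative function, so $b\mapsto\langle b\rangle$ is strictly increasing. For $b\in I_1\cap[a_{i-1},a_i]$ we have
\begin{equation}\label{branch}
\langle\tau_ib\rangle=\langle\tau_ia_{i-1}\rangle+\epsilon_i\L_*(\langle b\rangle-\langle a_{i-1}\rangle).
\end{equation}
Thus the $2n$ elements $\langle\tau_ia_{i-1}\rangle-D_0$ and $\langle\tau_ia_i\rangle-D_0$ are computed recursively from the signs, the $E_j$, and the $D_j$ with $j\ge1$. If $\tau$ is surjective, the least of them is $-D_0$, so $\Phi$ preserves $D_0$ automatically.

Let $S$ be the set of $b\in I_1$ such that $\Phi\langle b\rangle=\langle h(b)\rangle$ for some $h(b)\in I_1'$. Then $h$ is well defined and strictly increasing on $S$. It takes $a_i$, $\tau_ia_{i-1}$ and $\tau_ia_i$ to the corresponding points for $\tau'$. If $b\in S\cap[a_{i-1},a_i]$, then $h(b)\in[a_{i-1}',a_i']$, and \eqref{branch} gives $\tau_ib\in S$ and $h\tau_ib=\tau_i'hb$. If instead $\tau_ib\in S$, then $h(\tau_ib)$ lies in the range of $\tau_i'$, and so equals $\tau_i'b'$ with $b'\in I_1'$. Now \eqref{branch} gives $\L_*\Phi\langle b\rangle=\L_*\langle b'\rangle$, whence $b\in S$. Therefore $S=I_1$, and by symmetry $h$ is onto.

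Finally, an increasing bijection between dense subsets of $I$ extends to a homeomorphism, which intertwines the branches by continuity.
\end{proof}

\begin{corollary}
Let $\tau,\tau'$ be continuous and surjective, with $I_1$ and $I_1'$ dense. There is an increasing conjugacy between them iff $\epsilon_1=\epsilon_1'$ and some isomorphism of their triples takes $(E_1,\dots,E_n)$ to $(E_1',\dots,E_n')$.
\end{corollary}

\begin{proof}
For a continuous map the signs alternate, and $D_i=0$ for $i\ge1$.
\end{proof}

For transitive maps $I_1$ is dense \cite[Prop.~5.8]{Shu1}, so this contains \cite[Thm.~6.2]{Shu2}. Theorem \ref{class} also covers all transitive discontinuous maps, including minimal interval exchanges. Density cannot be omitted from the statements about conjugacy, since $x\mapsto x$ and $x\mapsto x^2$ are combinatorially equivalent.

\section{The range of the invariant}

Put $\Lambda=\Z[t,t^{-1}]$ and $z=t^{-1}$. For a $\Lambda$ module $G$, let $G_\tor$ be the submodule of elements killed by some nonzero element of $\Lambda$.

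\begin{definition}
A \emph{scaled module} is a finitely generated $\Lambda$ module $G$, torsion free as an abelian group, with a number $s>1$ and a nonzero homomorphism $\omega:G\to\R$ such that $\omega(tg)=s\,\omega(g)$. We give $G$ the strict order from $\omega$. We write $r$ for the rank of $G$ over $\Lambda$, $V$ for the finite dimensional space $G_\tor\otimes\C$, and $W\subset\R$ for the span of $\omega(G)$ over the field $\Q(s)$. We call $G$ \emph{admissible} if the following hold.
\begin{itemize}
\item[(A)] The characteristic polynomial of $t$ on $V$ has integer coefficients.
\item[(B)] The eigenvalues of $t$ on the kernel of $\omega:V\to\C$ have modulus less than $s$.
\item[(C)] If $r=0$, the net traces of $t$ on $V$ are nonnegative.
\item[(D)] If $r>0$ and $\dim W=1$, then $s$ is not a Pisot number.
\end{itemize}
We call $G$ \emph{exceptional} if $r>0$, $\dim W=1$, and $s$ is a Salem number.
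\end{definition}

Recall that an algebraic integer $s>1$ is a Pisot number if its other conjugates (if any) lie in the open unit disc. It is a Salem number if they lie in the closed disc, with at least one on the circle. Note that $r=0$ iff $G$ has finite rank as an abelian group.

Let $G^{(N)}$ be the triple consisting of $G^N$, the product order, and the automorphism $(g_1,\dots,g_N)\mapsto(tg_N,g_1,\dots,g_{N-1})$.

\begin{theorem}\label{main}
\begin{enumerate}
\item If $\tau$ is piecewise monotonic, transitive and not essentially injective, then its dimension triple is $G^{(N)}$ for some $N\ge1$ and some admissible scaled module $G$.
\item If $G$ is admissible and not exceptional, then every $G^{(N)}$ is the dimension triple of such a map. For $N=1$ the map can be taken topologically exact and piecewise linear with slope $s$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of (i)]
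In Theorem \ref{shultz}(ii), take $G=G_1$, $t=\L_*^N$, $s=e^{Nh}$ and $\omega=\mu/\mu(X^1)$. The group $DG(\tau)$ is finitely generated over $\Z[\L_*^{\pm N}]$, hence so is its summand $G$. So $G$ is a scaled module, and the maps $\L_*^{i-1}:G\to G_i$ identify the triple with $G^{(N)}$. By Lemma \ref{torsion}, $r=0$ iff $Y$ is finite.

(A) A torsion element is represented by a function $f$ such that the functions $\L^{Nk}f$ span a finite dimensional space. They are then constant on the atoms of one finite partition, so they generate a finitely generated group. Hence $f$ is killed by a monic integer polynomial in $\L^N$. The characteristic polynomial of $t$ is therefore rational, with algebraic integers as roots.

(B) An eigenvector in the kernel of $\omega$ is represented by a complex step function $f\neq0$, supported in $X^1$, with $\L^Nf=\lambda f$ and $\mu(f)=0$. By Theorem \ref{shultz}(ii), $(\lambda/s)^kf\to0$.

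(C) If $Y$ is finite, enlarge it to a finite forward invariant subset of $I_1$ containing the endpoints of the intervals that make up $X^1$. Cut $X^1$ at these points. Then $\L^N$ acts on the resulting intervals by a nonnegative integer matrix, and each step function supported in $X^1$ is carried into their span by a power of $\L^N$. So $t$ has the nonzero spectrum of this matrix.

(D) Suppose that $s$ is a Pisot number and $\dim W=1$, so that $W=\Q(s)$. For $x\in X^1$ let $u(x)=\mu\{x'\in X^1\mid x'\le x\}/\mu(X^1)$. This function is at most two-to-one, and $u(b^\pm)\in\omega(G)$ for $b\in I_1$. Also $u(\sigma^Nx)=\pm s\,u(x)+\beta$, where $\beta$ ranges over a finite subset of $\omega(G)$. We use the argument of \cite{Sch}. Along the $\sigma^N$-orbit of a point $b^\pm\in X^1$, the values of $u$ have bounded denominators and lie in $[0,1]$. Their other conjugates are bounded, because the other conjugates of $s$ have modulus less than 1. So the orbit is finite. Thus $Y$ is finite and $r=0$.
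\end{proof}

Part (ii) is proved in \S\S5--8.

\begin{example}
Let $s$ be neither a Pisot nor a Salem number, and let $a\ne0$ be an integer. Give $\Lambda\oplus\Lambda/(t-a)$ the strict order from $(p,q)\mapsto p(s)$. This is the triple of an exact map iff $|a|<s$.

The largest root $s$ of $q(t)=t^3+3t^2-15t-46$ is about $3.89$, and the other roots are about $-3.21$ and $-3.68$. The module $\Lambda/(q)$, ordered by evaluation at $s$, does not occur, since $t$ has trace $-3$. But $\Lambda/(q)\oplus\Lambda$ occurs, for every extension of $\omega$ that is scaled by $s$.
\end{example}

\section{Perturbations of polynomial matrices}

Let $G$ be a scaled module satisfying (A) and (B), and put $p(z)=\det(1-zt|V)$. We write $1$ for identity matrices and $\one$ for vectors of ones. By (B), the only possible zero of $p$ in $|z|\le1/s$ is a simple zero at $1/s$. Fix $\rho\in(1/s,1)$ such that this remains true in the disc $\D=\{|z|\le\rho\}$.

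Let $\B\subset\Z((z))$ be the ring of integer Laurent series with radius of convergence greater than $\rho$. Put $\|\sum c_kz^k\|=\sum|c_k|\rho^k$. The norm of a matrix is the sum of the norms of its entries, and is submultiplicative. Since the coefficients are integers, an element of norm less than $\rho^k$ is divisible by $z^{k+1}$ in $\Z[[z]]$. We regard a series with nonnegative coefficients as a sum of \emph{terms} $z^k$, repeated according to multiplicity.

The following result is proved in the appendix.

\begin{proposition}\label{approx}
There is $m_0\ge2$ with the following property. Let $m\ge m_0$, and let $P$ be an $m\times m$ matrix with nonzero entries in $\B\cap z\Z_+[[z]]$. Assume that $\det(1-P)$ has a simple zero at $1/s$ and no other zero in $\D$. If $r=0$, assume also that $\det(1-P)=p$. Then there is a strictly positive vector $w=P(1/s)w$ such that for each $\varepsilon>0$, $G$ has columns of generators $e=(e_1,\dots,e_m)$, $y=(y_1,\dots,y_r)$ and defining relations
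\[
e=P'e+By,
\]
where $P',B$ are matrices over $\Lambda$, and $\|P'-P\|$, $\|B\|$, $|\omega(e)-w|$ and $|\omega(y)|$ are less than $\varepsilon$.
\end{proposition}

The matrix $P'$ may have negative coefficients, and we now show how to remove them. An $m\times m$ matrix $P_0$ over $z\Z_+[z]$ defines a graph. It has vertices $1,\dots,m$, and for each term $z^k$ of $(P_0)_{vv'}$ it has a path of length $k$ from $v$ to $v'$ through new vertices. Its adjacency matrix $A$ satisfies $\det(1-zA)=\det(1-P_0)$.

\begin{definition}
A \emph{frame} is a pair $(P_0,\Pi)$ of $m\times m$ matrices over $z\Z_+[z]$ such that $A$ is primitive with spectral radius $\alpha>1/\rho$, and each row of $\Pi$ has exactly one term, of degree at least 2.
\end{definition}

Given a frame and generators $e$, we introduce new generators $f=z^{-1}(e-P_0e)$, and a column $x$ indexed by the vertices of the graph. Here $x_v=e_v$ for $v\le m$, and $x_u=z^je_{v'}$ at a new vertex $u$ lying $j$ steps before $v'$. These definitions are equivalent to the relations
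\begin{equation}\label{core}
tx=Ax+\iota f,
\end{equation}
where $\iota f$ is $f$ padded with zeros. We write $F^-$ for the coefficientwise negative part of $F$.

\begin{lemma}\label{absorb}
For each frame there is $\varepsilon_0>0$ with the following property. Let $F$ be an $m\times m$ matrix over $z^2\Z[z]$ with $\|F^-\|<\varepsilon_0$, whose coefficients have modulus at most $M\ge1$. Let $T$ be any column of $\Lambda$-combinations of $e$ and other generators. Then the relations $e=(P_0+\Pi+F)e+T$ are equivalent to \eqref{core} together with relations
\begin{equation}\label{aux}
f_v=\sum_{k\ge1}z^k(a_{vk}x+b_{vk}f)+z^{-1}T_v\qquad(1\le v\le m).
\end{equation}
Here the sums are finite, $a_{vk}$ and $b_{vk}$ are nonnegative integer rows, and for each $v$ some $a_{vk}$ is nonzero. The entries of these rows are bounded in terms of $M$ and the frame only.
\end{lemma}

\begin{proof}
The given relations are equivalent to \eqref{core} and $f=z^{-1}(\Pi+F)e+z^{-1}T$. Fix $v$, and write the $v$th entries of $z^{-1}\Pi e$ and $z^{-1}Fe$ as $z^{k_0}h_{k_0}x$ and $\sum z^kF_kx$. Here $k_0\ge1$ and $h_{k_0}$ is a unit row vector.

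We will choose integer rows $g_k$ for $k_0\le k\le k_3$, with $g_{k_3}=0$, such that
\[
0\le g_k\le h_k-F_k^-,\qquad\text{where } h_{k+1}=g_kA.
\]
By \eqref{core}, $z^kg_kx=z^{k+1}h_{k+1}x+z^{k+1}g_k\iota f$. Summing over $k$ gives
\[
z^{k_0}h_{k_0}x=\sum_k z^k(h_k-g_k)x+\sum_kz^{k+1}g_k\iota f.
\]
This yields \eqref{aux} with $a_{vk}=h_k-g_k+F_k$. These rows are nonnegative provided that $F_k^-=0$ for $k$ outside $[k_0,k_3]$.

By the Perron--Frobenius theorem there are $c_1,c_2>0$ and $k_1\ge k_0$ such that all entries of $A^j$ are at most $c_2\alpha^j$, and $h_{k_0}A^{k-k_0}\ge c_1\alpha^k\one$ for $k\ge k_1$. Take $\varepsilon_0$ less than $\rho^{k_1}$ and $c_1\rho/2c_2$, for every $v$. Then $F_k^-=0$ for $k<k_1$. We begin with $g_k=h_k-F_k^-$. Since $1/\alpha<\rho$, for $k\ge k_1$ this choice gives
\[
g_k=h_{k_0}A^{k-k_0}-\sum_{j\le k}F_j^-A^{k-j}\ge(c_1-c_2\varepsilon_0/\rho)\alpha^k\one\ge\tfrac12c_1\alpha^k\one.
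\]
Since $\alpha>1$, rounding a large left Perron eigenvector gives an integer row $g\ge0$ with $gA\ge g+M\one$. Let $k_2\ge k_1$ be least with $\frac12c_1\alpha^{k_2}\one\ge g$. From $k=k_2$ on we take $g_k=g$ instead, which is allowed by the choice of $g$. At some $k_3>\max(k_2,\deg F)$ we put $g_{k_3}=0$, so that $a_{vk_3}=gA\ne0$. All $h_k$ and $g_k$ are bounded in terms of $k_2$ and $g$, and these depend only on $M$ and the frame.
\end{proof}

\section{Interval maps built from presentations}

\begin{definition}\label{lists}
A \emph{positive presentation} of a scaled module $G$ consists of a finite set $\V$ of generators with a distinguished member $e_1$, further generators $y_1,\dots,y_r$, and defining relations $tv=S_v$ for $v\in\V$. Each $S_v$ is a formal sum of \emph{full} summands $v'\in\V$, \emph{left} summands $y_l$, and \emph{right} summands $e_1-y_l$. We require the following.
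\begin{itemize}
\item[(a)] $\omega$ is positive on $\V$ and on each $y_l$ and $e_1-y_l$.
\item[(b)] The $\V\times\V$ matrix that counts the full summands is primitive.
\item[(c)] If $r>0$, then $S_{e_1}$ has only full summands, one of which is $e_1$. Any $S_v$ with a left or right summand also has the full summand $e_1$. Each $y_l$ occurs as a summand.
\end{itemize}
\end{definition}

Such a presentation defines a map $\tau$. Order $\V$ with $e_1$ last, and place intervals $J_v$ of length $\omega(v)$ side by side in this order. (We suppress the final rescaling to $[0,1]$.) Let $q_l\in J_{e_1}$ be the point at distance $\omega(y_l)$ from the left end. The \emph{target} of a full summand $v'$ is $J_{v'}$. The targets of $y_l$ and $e_1-y_l$ are the parts of $J_{e_1}$ to the left and to the right of $q_l$.

List the summands of $S_v$ so that the left endpoints of their targets do not increase, putting left summands before the full summand $e_1$. Cut $J_v$ into corresponding \emph{pieces}, and let $\tau$ map each piece onto its target with slope $s$. The lengths match, because $s\,\omega(v)=\omega(S_v)$.

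\begin{proposition}\label{geom}
Suppose that the points $\tau^kq_l$, for $k\ge0$ and $1\le l\le r$, are all distinct, and that none is an endpoint of a piece. Then $\tau$ is topologically exact, and its dimension triple is $G$.
\end{proposition}

\begin{proof}
We first prove exactness. By (b), it suffices to show that some image of a given open interval contains some $J_v$. By (c) and the order of the summands, the last piece of each $J_v$ has a full target. So a neighborhood in $J_v$ of its right endpoint is mapped to longer and longer sets of the same kind, until it covers a last piece, and then its image contains some $J_{v'}$. If $r>0$, the first piece of $J_{e_1}$ has target $J_{e_1}$, so a neighborhood in $J_{e_1}$ of its left endpoint also grows to cover $J_{e_1}$.

Since $s>1$, some image of the given interval has an endpoint $c$ of a piece in its interior. If $c$ is an endpoint of some $J_v$, or if the piece to the left of $c$ belongs to a full or right summand, we obtain a neighborhood of the first kind. Otherwise that piece belongs to a left summand. The next piece then belongs to a left summand or to $e_1$, and we obtain a neighborhood of the second kind. So $\tau$ is exact.

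Next we show that all endpoints of pieces lie in $I_1$. Where two pieces of one $J_v$ meet, $\tau$ jumps downward, so such points are in $C$. Suppose that the left endpoint of $J_{v'}$ is not in $I_1$, and that $v'$ is a full summand of $S_v$. The left endpoint of the corresponding piece is then not in $I_1$, so it is the left endpoint of $J_v$. By (b), no $J_v$ would have its left endpoint in $I_1$, which is false for the leftmost one. This proves the claim, and by (c) each $q_l$ is in $I_1$ as well.

Let $\mathcal M$ be the $\Z[t]$ module with the given generators and relations, so that $G=\mathcal M[t^{-1}]$. Define $\theta:\mathcal M\to C(X,\Z)$ by sending each generator to the characteristic function of its target, with $t$ acting as $\L$. The relations are respected, by the construction of $\tau$. As a group, $\mathcal M$ is spanned by $\V$ and the elements $t^ky_l$ with $k\ge0$.

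Let $Z_{-1}$ be the set of endpoints of the $J_v$, and let $Z_k$ consist of $Z_{-1}$ and the points $\tau^jq_l$ with $j\le k$. Note that $\htau$ takes all endpoints of pieces into $Z_0$. By \eqref{jump} and induction, $\theta(t^ky_l)$ has a jump at $\tau^kq_l$, and all its other jumps lie in $Z_{k-1}$. Hence the functions $\theta(v)$ and $\theta(t^ky_l)$ are independent, and $\theta$ is injective. So is the induced map $G\to DG(\tau)$.

The functions $\L I(a_{i-1},a_i)$ and $I(\tau_ia_i,\tau_{i+1}a_i)$ have their jumps in $Z_0$, so they lie in $\theta(\mathcal M)$. By Theorem \ref{shultz}(i), $G\to DG(\tau)$ is onto. Finally, $\L$ scales Lebesgue measure by $s$, and this measure pulls back to $\omega$. By Theorem \ref{shultz}(iii), the two orders agree.
\end{proof}

We will obtain positive presentations from Lemma \ref{absorb} as follows. Suppose that \eqref{aux} reads $f_v=\sum_{k=1}^Kz^kS_{vk}$, where each $S_{vk}$ is a sum of entries of $x$ and $f$ and of left and right summands, and $S_{vK}$ is not empty. Introduce \emph{auxiliary} generators $f_{vj}=\sum_{k>j}z^{k-j}S_{vk}$ for $1\le j<K$. With $f_{v0}=f_v$ and $f_{vK}=0$, the relation \eqref{aux} becomes
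\begin{equation}\label{chain}
tf_{vj}=S_{v,j+1}+f_{v,j+1}\qquad(0\le j<K).
\end{equation}
Let $\V$ consist of the entries of $x$ and $f$ and the auxiliary generators, with the relations \eqref{core} and \eqref{chain}. Condition (b) holds, since the graph of full summands is strongly connected and contains the graph of $A$. Condition (a) holds if $\omega$ is positive on $e$, $f$, $y_l$ and $e_1-y_l$. We always put the auxiliary generators first in $\V$. Then each $S_v$ has at most one auxiliary summand, and it is listed last.

\section{Modules of finite rank and primitive matrices}

\begin{lemma}\label{frame}
Let $p=\det(1-zA_1)$, where $A_1$ is a primitive integer matrix of spectral radius $s>1$, and suppose that $1/s$ is the only zero of $p$ in $\D$. Then there are frames of arbitrarily large size with $\det(1-P_0-\Pi)=p$ and with all entries of $P_0$ nonzero.
\end{lemma}

\begin{proof}
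Start with $P=zA_1$. The following operations on matrices over $z\Z_+[z]$ preserve $\det(1-P)$.
\begin{itemize}
\item[(1)] If $P_{vv}=0$, delete $v$ and replace each $P_{uu'}$ by $P_{uu'}+P_{uv}P_{vu'}$.
\item[(2)] If $z^k$ is a term of $P_{vu}$ with $u\ne v$, add $z^k$ times row $u$ of $1-P$ to row $v$.
\item[(3)] Write row $v$ as a sum of nonnegative rows, and replace $v$ by vertices having these rows, each with a copy of column $v$.
\end{itemize}
Using (1), we make $P$ irreducible with nonzero diagonal entries. If it now has size 1, it has at least two terms since $s>1$, and we apply (3) once. Then $P(1)-1$ is nonnegative and irreducible, and (2) adds row $u$ of this matrix to row $v$. By repeating (2) we make all entries of $P(1)$ as large as we wish. By (3), we then obtain a matrix of arbitrarily large size $m\ge2$ with all entries nonzero.

Let $n$ be large. For $v=1,\dots,m$ in turn, choose $u\ne v$ and terms $z^a$ of $P_{vu}$ and $z^b$ of $P_{uu}$, and apply (2) successively to $z^a,z^{a+b},\dots,z^{a+(n-1)b}$. All entries stay nonzero, and $P_{vv}$ gains a term of degree greater than $n$. Each of these $m$ stages multiplies $\|1-P\|$ by at most $1+1/(1-\rho)$, so $\|P\|$ is bounded independently of $n$.

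Let $\Pi$ be the diagonal matrix of the $m$ terms just found, and put $P_0=P-\Pi$. All entries of $P_0$ are nonzero, so $A$ is irreducible. As $n\to\infty$, $\det(1-P_0)\to p$ uniformly on $\D$. By Rouch\'e's theorem, for large $n$ it has exactly one zero in $\D$, and this zero is interior. Hence $A$ is primitive, with $\alpha>1/\rho$.
\end{proof}

\begin{theorem}\label{rankzero}
An admissible scaled module $G$ with $r=0$ has a positive presentation. Hence it has defining relations $tv=\sum_{v'}A'_{vv'}v'$ with $A'$ primitive, and it is the triple of a topologically exact map of slope $s$.
\end{theorem}

\begin{proof}
Here $\omega$ is nonzero on $V$, so by (B), $s$ is a simple eigenvalue of $t$ that dominates the others. By (A), (C) and Theorem \ref{kor}, $p=\det(1-zA_1)$ with $A_1$ primitive. Take a frame of size at least $m_0$ from Lemma \ref{frame}, and apply Proposition \ref{approx} to $P=P_0+\Pi$. For small $\varepsilon$, the vectors $\omega(e)$ and $\omega(f)$ are close to $w$ and $s\,\Pi(1/s)w$, and so are positive. Also $F=P'-P$ satisfies the hypotheses of Lemma \ref{absorb}. With $T=0$, the relations \eqref{core} and \eqref{chain} form a positive presentation. The hypothesis of Proposition \ref{geom} is vacuous.
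\end{proof}

\begin{corollary}[Generalized Spectral Conjecture over $\Z$]\label{gsc}
A square integer matrix is shift equivalent over $\Z$ to a primitive matrix iff its nonzero spectrum satisfies the conditions of Theorem \ref{kor}.
\end{corollary}

\begin{proof}
Two integer matrices $A',A''$ are shift equivalent over $\Z$ iff the $\Lambda$ modules presented by $1-zA'$ and $1-zA''$ are isomorphic, cf.\ \cite[\S2]{BS}. Necessity is therefore clear. For sufficiency, let $G$ be the module of the given matrix, and let $s$ be its dominant eigenvalue. The product of the nonzero eigenvalues is a nonzero integer. So if $s\le1$, the nonzero spectrum is $(1)$, and $G$ is the module of the matrix $(1)$. If $s>1$, an eigenvector for $s$ makes $G$ an admissible scaled module, and Theorem \ref{rankzero} applies.
\end{proof}

Over $\Z$, shift equivalence implies strong shift equivalence \cite{Eff}, so the strong form of the conjecture holds over $\Z$ as well.

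\section{Modules of infinite rank}

\begin{theorem}\label{posrank}
An admissible scaled module $G$ with $r>0$ that is not exceptional is the triple of a topologically exact map of slope $s$.
\end{theorem}

\begin{proof}
\emph{Step 1: a first presentation.} Write $1=\sum_{k\ge1}d_ks^{-k}$ with bounded integers $d_k\ge0$, where $d_1\ge1$ and infinitely many $d_k$ are nonzero. (The quasi-greedy expansion will do.) The only zero of $1-\sum d_kz^k$ in $|z|\le1/s$ is a simple zero at $1/s$. We take $\rho$ so close to $1/s$ that this remains true in $\D$.

Let $m=m_0$. Split $\sum d_kz^k$ as $\gamma_1+\dots+\gamma_m$, where each $\gamma_v$ has infinitely many terms and $z$ is a term of $\gamma_1$. Put $P_{vv'}=\gamma_v$, so that $\det(1-P)=1-\sum d_kz^k$. Let $P_0$ be the truncation of $P$ at a degree so high that its entries are nonzero and $\det(1-P_0)$ has a zero in $(0,\rho)$. Its graph is irreducible and has a loop of length 1 at the vertex 1. So if $\Pi$ consists of one term from each row of $P-P_0$, then $(P_0,\Pi)$ is a frame.

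Put $\kappa=r(1+s/(1-\rho))$. Proposition \ref{approx} gives a presentation $e=P'e+By$ such that $F_0=P'-P_0-\Pi$ and $B$ are divisible by $z^2$, and
\begin{equation}\label{small}
\omega(e)>0,\quad\omega(f)>0,\quad|\omega(y_l)|<\omega(e_1),\quad\|F_0^-\|+\kappa\|B\|<\varepsilon_0.
\end{equation}
If $\dim W\ge2$, we may assume that two of the $\omega(e_v)$ are independent over $\Q(s)$. If they are not, replace $e_2$ by $e_2+z^ky_l$ for a suitable $l$ and large $k$.

\emph{Step 2: a second functional.} We choose a complete valued field $K$, an element $\lambda\in K$ with $|\lambda|>1$, and an additive map $\varphi:W\to K$ with $\varphi(su)=\lambda\varphi(u)$.

If $\dim W\ge2$, take $K=\C$ and $\lambda=s$, and let $\varphi$ be a $\Q(s)$-linear functional that vanishes on some $\omega(e_v)$ but not on all of them. If $\dim W=1$, rescale $\omega$ so that $W=\Q(s)$. Now $s$ is neither a Pisot nor a Salem number. If $s$ is transcendental or an algebraic integer, there is therefore an embedding $\varphi:\Q(s)\to\C$ such that $\lambda=\varphi(s)\ne s$ and $|\lambda|>1$. If $s$ is algebraic but not integral, there is an embedding $\varphi$ in a $p$-adic field with $|\varphi(s)|>1$.

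Put $\psi=\varphi\circ\omega$. For a row $c\in\Z((z))^m$ with bounded coefficients, define
\[
\Omega(c)=c(1/s)\,\omega(e)\in\R,\qquad\Psi(c)=c(1/\lambda)\,\psi(e)\in K.
\]
We claim that there is such a row $c$ with $\Omega(c)=0$ and $\Psi(c)\ne0$. Greedy expansions in base $s$ show that $\Omega$ is onto, and that small real numbers come from rows with digits bounded by $s$ and divisible by high powers of $z$. So if the claim failed, we would have $\Psi=\Phi\circ\Omega$ for a continuous additive map $\Phi:\R\to K$. Such a map is zero if $K$ is $p$-adic, and is multiplication by a constant if $K=\C$. But $\Phi(s^j\omega(e_v))=\lambda^j\psi(e_v)$ for all $j$ and $v$, which is impossible for each of our choices of $\varphi$.

For $l=1,\dots,r$ in turn, expand $\omega(y_l)/\omega(e_1)$ greedily, with a sign, to get a row $Q_l^0$ with $\Omega(Q_l^0)=\omega(y_l)$ and $\|Q_l^0\|\le s/(1-\rho)$. Put
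\[
Q_l=Q_l^0+z^ac+z^bc,\qquad\xi_l=\psi(y_l)-\Psi(Q_l).
\]
For a suitable large $a$, the values of $\xi_l$ are distinct as $b\to\infty$ and have a nonzero limit. So $a$ and $b$ can be chosen such that
\begin{equation}\label{xi}
\xi_l\ne0,\qquad\xi_l/\xi_{l'}\notin\pm\lambda^\Z\quad(l'\ne l).
\end{equation}
We take them so large that the matrix $Q$ with rows $Q_l$ has entries in $z\Z[[z]]$ and $\|Q\|\le\kappa$. Its coefficients are bounded.

\emph{Step 3: a positive presentation.} Let $n$ be large. All implied constants below are independent of $n$. Let $Q^{[2n]}$ be the truncation of $Q$ at degree $2n$, and replace the generators $y_l$ by
\[
y_l'=\pm z^{-n}(y_l-Q_l^{[2n]}e).
\]
Since $\Omega(Q_l)=\omega(y_l)$, we have
\begin{equation}\label{yprime}
\omega(y_l')=O(s^{-n}),\qquad\psi(y_l')=\pm\lambda^n(\xi_l+o(1)).
\end{equation}
In particular $\omega(y_l')\ne0$, and we choose the sign so that $0<\omega(y_l')<\omega(e_1)$. The relations become $e=(P'+BQ^{[2n]})e+z^nB'y'$, where $B'$ is $B$ with some columns negated.

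Write $B'=B_1-B_2$ with $B_1,B_2$ over $z^2\Z_+[z]$ and no zero column in $B_1$. We let this choice depend only on the signs. With $H=(B_1+B_2)\one$, put
\begin{align*}
T&=z^n\bigl(B_1y'+B_2(e_1\one-y')+He_1\bigr),\\
F&=F_0+BQ^{[2n]}-z^n(B_2\one+H)(1,0,\dots,0).
\end{align*}
The relations now read $e=(P_0+\Pi+F)e+T$. The coefficients of $F$ are $O(1)$, and by \eqref{small}, $\|F^-\|<\varepsilon_0$ for large $n$. So Lemma \ref{absorb} applies, and \eqref{core} and \eqref{chain} form a positive presentation, with $y'$ in place of $y$. Condition (c) of Definition \ref{lists} follows from the loop at the vertex 1 and the choice of $H$ and $B_1$. Moreover, each $S_v$ has $O(1)$ summands.

\emph{Step 4: the orbits of the points $q_l$.} In each $J_v$ we use the distance $u$ from the left end as a coordinate. On a piece, $\tau$ has the form $u\mapsto su-\omega(d)$. Here $d$ is the sum of the summands listed earlier, minus $y_l'$ if the piece belongs to $e_1-y_l'$. An auxiliary summand is listed last, so it never occurs in $d$. Thus $d$ is a signed sum of $O(1)$ entries of $x$, $f$ and $y'$. Only $y'$ depends on $n$, so by \eqref{yprime}, $|\psi(d)|\le\Delta$ for some $\Delta=O(|\lambda|^n)$. In the same way we may assume that $|\varphi(u)|\le\Delta$ at each point where two pieces of one $J_v$ meet.

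Let $u_j\in W$ be the coordinate of $\tau^jq_l$, so that $u_0=\omega(y_l')$. On the first piece of $J_{e_1}$ the map is $u\mapsto su$. By \eqref{yprime}, there is a constant $n_0$ such that $\tau^jq_l$ is interior to this piece for all $j\le n-n_0$. Let $j>n-n_0$, and suppose that the earlier points of the orbit are interior to pieces. Then $\tau^jq_l$ is interior to some $J_v$, and
\[
|\lambda^{-j}\varphi(u_j)-\varphi(u_0)|\le\Delta\sum_{i>n-n_0}|\lambda|^{-i}=O(1).
\]
For large $n$, it follows from \eqref{yprime} that $|\varphi(u_j)|\ge\frac12|\lambda|^j|\varphi(u_0)|>\Delta$. Hence $\tau^jq_l$ is interior to a piece. By induction, the orbit never meets an endpoint of a piece.

The same estimate shows that $\lambda^{-j}\varphi(u_j)$ converges as $j\to\infty$, to a limit $\zeta_l=\pm\lambda^n(\xi_l+o(1))$. If $\tau^jq_l=\tau^{j'}q_{l'}$, then $\lambda^j\zeta_l=\lambda^{j'}\zeta_{l'}$. The set $\pm\lambda^\Z$ is closed in $K\setminus\{0\}$, so for large $n$, \eqref{xi} forces $l=l'$ and then $j=j'$. Thus Proposition \ref{geom} applies.
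\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Theorems \ref{rankzero} and \ref{posrank} give an exact map $\tau_0$ with triple $G$. For $N\ge2$, define $\tau$ on $[0,N]$ by $\tau(x)=x+1$ for $x<N-1$, and $\tau(x)=\tau_0(x-N+1)$ otherwise. This map is transitive and not essentially injective. Its generalized orbit is the union of the $N$ translates of that of $\tau_0$. So its transfer operator acts on $N$ copies of $C(X,\Z)$ by $(f_1,\dots,f_N)\mapsto(\L_{\tau_0}f_N,f_1,\dots,f_{N-1})$, and its triple is $G^{(N)}$.
\end{proof}

\noindent\textbf{Remarks.} (i) Up to isomorphism there are only countably many exceptional modules, and we do not know whether any of them occurs. Suppose that $s$ is a Salem number for which the orbit of 1 under $x\mapsto sx\bmod1$ is infinite. By \cite[Prop.~10.5]{Shu2}, this map realizes the exceptional module $\Lambda$, ordered by evaluation at $s$. So a proof that (D) extends to Salem numbers would show that this orbit is always finite. That is a case of Schmidt's conjecture \cite{Sch}, and it remains open; see \cite{HH}. In the other direction, by Lemma \ref{torsion}, realizing an exceptional module requires an infinite orbit in $\Q(s)$ for a piecewise linear map with Salem slope and coefficients in $\Q(s)$. We know of no example.

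(ii) The maps constructed here are discontinuous, and we have not prescribed the class of the constant function 1. We make no claim about the range of the invariant on continuous maps.

\appendix

\section{Elementary operations on convergent integer series}

We keep the notation of \S5, and put $\D^*=\D\setminus\{0\}$. The ring $\B$ is Harbater's \cite{Har}, and the device in Lemma \ref{units}(i) is his. We need control of elementary operations over $\B$, and give direct proofs.

Call $f\in\B$ \emph{normalized} if its lowest coefficient is $\pm1$, that is, if $f$ is a unit of $\Z((z))$. Let $\nu(f)$ be the number of its zeros in $\D^*$, counted with multiplicity. If $b$ is normalized, $a\in\B$, and $a/b$ has no pole in $\D^*$, then $a/b\in\B$. In particular, a normalized $b$ with $\nu(b)=0$ is a unit.

\begin{lemma}\label{units}
Let $h$ be a real polynomial with $h(0)=1$ and all zeros in $\D^*$, and put $\mathcal A=\R[z]/(h)$.
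\begin{enumerate}
\item There is $f\in\B\cap(1+z\Z[[z]])$ with the same zeros in $\D^*$ as $h$.
\item The natural map $\B\to\mathcal A$ is onto. Each unit of $\mathcal A$ that is positive at the real zeros of $h$ is the image of a unit of $\B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $f=h\prod_{k\ge1}(1+c_kz^k)$, choosing real numbers $|c_k|\le\frac12$ successively so that the coefficient of $z^k$ is an integer. The product converges and has no zero in $|z|<1$.

(ii) Fix $n\ge1$ with $\|h\|\rho^n/(1-\rho)<\frac12$. Since $z$ is invertible in $\mathcal A$, each $a\in\mathcal A$ is represented by a real polynomial $f_a=z^ng$ with $\deg g<\deg h$, depending linearly on $a$. Choose $|c_k|\le\frac12$ successively so that $f=f_a+h\sum_{k\ge n}c_kz^k$ has integer coefficients. Then $f\in\B$ maps to $a$, and $\|f\|<\|f_a\|+\frac12$. For small $a$ we get $\|f\|<1$, so $1+f$ is a unit. Thus the image of $\B^\times$ is an open subgroup of $\mathcal A^\times$. It therefore contains the identity component, which consists of the units that are positive at the real zeros of $h$.
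\end{proof}

\begin{lemma}\label{euclid}
If $a,b\in\B$ and $b$ is normalized, then elementary operations over $\B$ carry $(a,b)$ to $(d,0)$ with $d$ normalized.
\end{lemma}

\begin{proof}
We use induction on $\nu(b)$. Dividing by an element from Lemma \ref{units}(i), we may assume that $a$ and $b$ have no common zero in $\D^*$. If $\nu(b)=0$, then $b$ is a unit and the result is clear.

Otherwise, list the distinct real zeros of $b$ in $\D^*$ in increasing order. Between each two consecutive ones at which $a$ has opposite signs, choose a nonzero point. Lemma \ref{units}(i) gives a normalized $f$ whose zeros in $\D^*$ are simple zeros at just these points. Then $\nu(f)<\nu(b)$, and after replacing $f$ by $-f$ if necessary, $a/f$ is positive at the real zeros of $b$. By Lemma \ref{units}(ii), there is a unit $u$ with $a\equiv uf\pmod b$. So $(a,b)$ can be carried to $(uf,b)$, and then to $(-b,uf)$, to which the inductive hypothesis applies.
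\end{proof}

\begin{lemma}\label{smith}
Let $R$ be an $m\times n$ matrix over $\B$ that is right invertible over $\Z((z))$. Suppose that its $m\times m$ minors have at most one common zero in $\D^*$, counting multiplicity. Then elementary row and column operations over $\B$ carry $R$ to $[\,\diag(d,1,\dots,1)\mid0\,]$, where $d$ is normalized and its zeros in $\D^*$ are the common zeros of the minors.
\end{lemma}

\begin{proof}
The ring $\Z((z))$ is Euclidean, with the modulus of the lowest coefficient as norm. So column operations over $\Z((z))$ make the first entry of the first row a unit. Truncating the multipliers at a high degree gives operations over $\Lambda$ that make this entry normalized. By Lemma \ref{euclid}, we can then clear the rest of the row. Deleting the first row and column leaves a matrix that is still right invertible over $\Z((z))$.

By repeating this, we reach $[R_1\mid0]$, where $R_1$ is triangular with normalized diagonal entries. The zeros of $\det R_1$ are the common zeros of the minors, so all diagonal entries but at most one are units. Use these to clear their rows and columns. Finally, the matrices $\diag(u,u^{-1})$ and the signed transpositions are products of elementary matrices, so the diagonal can be put in the stated form.
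\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
The ring $\Lambda$ is regular of dimension 2. Each of its maximal ideals contains a prime number, which acts injectively on $G$. By the Auslander--Buchsbaum formula, $G$ has projective dimension at most 1. Finitely generated projective $\Lambda$ modules are stably free. So for all $m$ beyond some $m_0\ge2$, $G$ has a column $g$ of $m+r$ generators with independent defining relations $Rg=0$, where $R$ is an $m\times(m+r)$ matrix.

By (A), $p$ is a unit of $\Z((z))$, and it kills $G_\tor$. Also $G/G_\tor$ embeds in a free module, and $\Z((z))$ is flat over $\Lambda$. Hence $G\otimes\Z((z))$ is torsion free, and so is free. Therefore $R$ is right invertible over $\Z((z))$. Over $\C[z,z^{-1}]$, the greatest common divisor of its maximal minors is $p$. Thus Lemma \ref{smith} applies to $R$. It also applies to $1-P$, which it carries to $\diag(\delta,1,\dots,1)$, where $\delta=\det(1-P)$.

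We keep track of the vector $\eta=\omega(g)\ne0$, which satisfies $R(1/s)\eta=0$. When $R$ is replaced by $U_1RU_2$, we replace $\eta$ by $U_2(1/s)^{-1}\eta$. We claim that we can reach
\begin{equation}\label{normal}
R=[\,\diag(\delta,1,\dots,1)\mid B_0\,],\qquad\eta=(\eta_1,0,\dots,0),
\end{equation}
for some matrix $B_0$ over $\B$, using elementary operations over $\B$ and invertible matrices over $\Lambda$.

If $r=0$, then $\det R$ is normalized and is a constant multiple of some $z^kp$. After multiplying a row by $\pm z^{-k}$ we have $\det R=p=\delta$, and Lemma \ref{smith} gives \eqref{normal}.

Let $r>0$, and put $R$ in the form given by Lemma \ref{smith}. The last column is zero, so $d$ can be multiplied by any unit by means of elementary column operations. We will use the fact that evaluation at $1/s$ maps $\B$ onto $\R$.

Suppose first that $p(1/s)=0$. Then we may take $d=\delta$, so that $G\otimes\B\cong\B/(\delta)\oplus\B^r$. The functional $\omega$ extends to this module, with $\B$ acting on $\R$ by evaluation at $1/s$. By (B) it is nonzero on $G_\tor$, which maps into the first summand. Hence $\eta_1\ne0$. Adding multiples of the zero columns to the first column leaves $R$ unchanged, and can be used to make the last $r$ entries of $\eta$ vanish. This gives \eqref{normal}.

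Suppose next that $p(1/s)\ne0$. Then we may take $d=1$, and the first $m$ entries of $\eta$ vanish. By operations on the last $r$ columns, we arrange that only $\eta_{m+1}$ is nonzero. Exchange columns $1$ and $m+1$, with a sign. Then add $\pm\delta$ times column $m+1$ to column 1, which does not change $\eta$ since $\delta(1/s)=0$. This again gives \eqref{normal}.

Now reverse the reduction of $1-P$. We obtain $R=[\,1-P\mid B_0'\,]$ and $\eta=(w,0)$, with $w=P(1/s)w\ne0$. The positive matrix $P(1/s)$ has spectral radius 1, because $1/s$ is the least positive zero of $\delta$. So after negating all generators if necessary, $w$ is strictly positive. Multiplying the last $r$ columns by a high power of $z$ makes $\|B_0'\|<\varepsilon/2$, and does not change $\eta$.

Only finitely many operations have been used. Replace the multiplier in each elementary operation by a sufficiently long truncation. The resulting operations are invertible over $\Lambda$, so they give a presentation of $G$. Its matrix and its vector $\eta$ are as close as we wish to $[\,1-P\mid B_0'\,]$ and $(w,0)$. Writing the matrix as $[\,1-P'\mid-B\,]$ completes the proof.
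\end{proof}

\end{document}
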